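\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[The geodesic in the lower tail]
{Non-colliding Brownian motions and the geodesic in the lower tail of last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We condition Brownian last passage percolation across $n$ lines on having value at most $\alpha\sqrt n$, where $\alpha<2$, and find the scaling limit of the geodesic. The limit is a random curve. It is chosen, by a single uniform random variable, from an explicit ordered family of curves. Earlier work on the lower tail, by Basu, Ganguly and Sly, showed in related models that the geodesic does not concentrate around any deterministic curve. We also obtain the limit shape of the conditioned environment. The proofs represent the conditioned model as two groups of non-colliding Brownian motions pressed against each other.
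\end{abstract}

\maketitle

\section{Introduction and results}\label{sect1}
\subsection{Introduction}\label{sect1.1}

Brownian last passage percolation is one of the basic solvable models in the KPZ class. Its value across $n$ lines is distributed as the largest eigenvalue of an $n\times n$ GUE matrix, \cite{Ba}, \cite{GTW}, and is therefore close to $2\sqrt n$. The maximizing path, called the geodesic, follows the diagonal, and its fluctuations converge to the directed geodesic, \cite{DOV}. The subject of this paper is the shape of the geodesic when the last passage value is conditioned to be macroscopically too small.

The question goes back to Deuschel and Zeitouni, \cite{DZ}, who studied longest increasing subsequences. They proved that the optimal path stays near the diagonal under an upper tail conditioning, and listed the lower tail as an open problem, \cite[\S 4]{DZ}. Much is now known in the upper tail, where the geodesic becomes rigid and has Brownian bridge fluctuations, see e.g. \cite{Li}, \cite{GHZ}, and \cite{BT} for the conditioned passage times. In the lower tail the whole environment has to change, and the strongest result that we know of is due to Basu, Ganguly and Sly, \cite{BGS}. They showed, for Poissonian and exponential weights and for a class of other lattice models, that the conditioned geodesic is not concentrated around any deterministic curve. This leaves open whether it has a scaling limit and what the limit is.

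We answer both questions for the Brownian model, in the whole lower tail. A two-dimensional region is foliated by explicit curves $X_u$, $0<u<1$, and the geodesic converges uniformly to $X_U$, where $U$ is uniform on $(0,1)$. Hence the position of the geodesic at one level is random, but it determines the entire macroscopic path.

Our starting point is Johansson's work on the tacnode process, \cite{Jo13}. There two groups of non-colliding Brownian motions are treated as a single system whose partition function is a Toeplitz determinant. The one-particle statistics are then contour integrals of a ratio of two such determinants, whose symbols differ by a fractional linear factor. If we cut last passage percolation between two lines, the two halves give two such groups, and the lower tail event says precisely that they do not collide. At $\alpha=2$ the groups touch, as in \cite{Jo13} and \cite{AFvM}. For $\alpha<2$ they are pressed together along an interval, and the law of the geodesic turns out to be the pressure between them. In this regime the Fredholm determinant that would replace the Toeplitz determinant, as in \cite{Jo13}, is exponentially small, so we analyze the ratio by loop equations instead. To pass from one level to the whole path we use a quantity, defined by pairs of disjoint paths, which is monotone in the level but has the same limit law at every level.

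Several other ingredients are borrowed. The extraction of moments by differential operators is the method of Bufetov and Gorin, \cite{BuG}, and for loop equations see e.g. \cite{Jo98}. The description of non-colliding paths by the complex Burgers equation is due to Matytsin, \cite{Ma}, see also \cite{Gu}. The merger of two groups was studied in a lattice model, at a physics level of rigour, in \cite{PGA}. The cost of making two paths disjoint has been used to study geodesics in the directed landscape, see e.g. \cite{DP}.

\subsection{Results}\label{sect1.2}

Let $B_1,\dots,B_n$ be independent standard Brownian motions on $[0,1]$. A \emph{path} is a sequence $\gamma$ with $0=\gamma_0\le\gamma_1\le\dots\le\gamma_n=1$, and its weight is
\begin{equation}\label{1.1}
W(\gamma)=\sum_{i=1}^n\big(B_i(\gamma_i)-B_i(\gamma_{i-1})\big).
\end{equation}
Set $L=\max_\gamma W(\gamma)$ and let the \emph{geodesic} $\Gamma$ be a maximizer. Let $L_k(x)$ be the maximum of the sum of the first $k$ terms in (\ref{1.1}) over paths with $\gamma_k=x$. Fix a real number $\alpha<2$ and write
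\begin{equation*}
a=\alpha\sqrt n,\qquad C=\{L\le a\},\qquad \PP_\alpha=\PP(\,\cdot\,|\,C).
\end{equation*}
Define $b\in(0,1)$ and $\theta>0$ by
\begin{equation}\label{1.2}
\alpha=3b-\frac1b,\qquad \theta=\frac{(1-b^2)^2}{b}.
\end{equation}
It is known that
\begin{equation}\label{1.3}
\lim_{n\to\infty}\frac{\log\PP(C)}{n^2}=-I(\alpha),\qquad
I(\alpha)=\frac1{2b^2}-\log b+\frac{5b^2}2-\frac{3b^4}4-\frac94.
\end{equation}
This follows from the large deviation principle for GUE in \cite{BAG} and the constrained equilibrium measure computed in \cite{BDG}, \cite{DM}. Note that $I'(\alpha)=-\theta$.

Some functions are needed to describe the limit. Set
\begin{equation}\label{1.4}
z(w)=\frac{w-b^2}{bw(w-1)}=\frac bw+\frac{1-b^2}{b(w-1)},\qquad \eta(w)=\frac{b(w-1)^2}{w}.
\end{equation}
Then $z$ maps the upper half plane $\mathbb C_+$ into the lower one. For $0<x,t<1$ and $w\in\mathbb C_+$ define, with principal logarithms,
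\begin{align}
S(w)&=\alpha+\eta(w)-(1-x)z(w)-\frac{1-t}{z(w)},\label{1.5}\\
A(w)&=\log w-\frac{1-b^2}{w}+\frac{b^2}{2w^2}-\frac{1-x}2z(w)^2+(1-t)\log z(w).\label{1.6}
\end{align}
They are related by $dA=z\,dS$. Consider the equations
\begin{equation}\label{1.7}
\im S(w)=\im A(w)=0,\qquad w\in\mathbb C_+.
\end{equation}
For a given $w$ these are two linear equations in $(x,t)$. The following lemma will be proved in section \ref{sect4}.

\begin{lemma}\label{lem1.1}
For each $t\in(0,1)$ there are numbers $0<x_-(t)<x_+(t)<1$ such that (\ref{1.7}) is solvable if and only if $x_-(t)<x<x_+(t)$. The solution $w(x,t)$ is then unique. The function
\begin{equation}\label{1.8}
p(x,t)=\frac{|\im z(w(x,t))|^3}{3\pi\theta},
\end{equation}
extended by zero to the remaining $x\in[0,1]$, is a continuous probability density in $x$.
\end{lemma}

Write $\Psi(x,t)=\int_0^xp(y,t)\,dy$. Our first result describes the conditioned environment.

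\begin{theorem}\label{thm1.2}
Fix $t\in(0,1)$ and let $k=[tn]$. Then
\begin{equation}\label{1.9}
\sup_{0\le x\le1}\EE_\alpha\left|\frac1{n^{3/2}}\sum_{i=1}^kB_i(x)+\theta\int_0^x(1-\Psi(y,t))\,dy\right|\to0
\end{equation}
as $n\to\infty$. If $x_-(t)<x<x_+(t)$, then $L_k(x)/\sqrt n\to S(w(x,t))$ in $\PP_\alpha$-probability.
\end{theorem}

The proof is given in section \ref{sect2}. For $0<u,t<1$ define $X_u(t)$ by
\begin{equation}\label{1.10}
\Psi(X_u(t),t)=u,
\end{equation}
and set $X_u(0)=0$, $X_u(1)=1$. The main result is the following.

\begin{theorem}\label{thm1.3}
Each $X_u$ is continuous and non-decreasing on $[0,1]$. Let $U_n=\Psi(\Gamma_{[n/2]},1/2)$. Under $\PP_\alpha$, as $n\to\infty$,
\begin{equation}\label{1.11}
\sup_{0\le t\le1}\big|\Gamma_{[tn]}-X_{U_n}(t)\big|\to0
\end{equation}
in probability, and $(U_n,\theta n^{3/2}(a-L))$ converges in distribution to a pair of independent random variables, uniform on $(0,1)$ and standard exponential respectively. In particular the limit law of $\Gamma_{[tn]}$ has density $p(\cdot,t)$.
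\end{theorem}

We prove this in section \ref{sect3}. When $\alpha$ approaches its typical value the curves become algebraic, and they are all multiples of a single profile.

\begin{proposition}\label{prop1.4}
Let $\epsilon=\sqrt{1/b-b}$, so that $\epsilon^2\sim(2-\alpha)/2$ as $\alpha\uparrow2$. For $0<u,t<1$,
\begin{equation}\label{1.12}
\lim_{\alpha\uparrow2}\frac{X_u(t)-t}{\epsilon}=8\,y_u\,\big(q(1-q)\big)^{3/2},
\end{equation}
where $q\in(0,1)$ solves $3q^2-2q^3=t$ and $y_u$ is the $u$-quantile of the density $\frac8{3\pi}(1-y^2)^{3/2}$ on $[-1,1]$.
\end{proposition}

The proof is at the end of section \ref{sect3}.

\begin{remark}\label{rem1.5}\rm
We expect (\ref{1.12}) to describe the directed geodesic conditioned on a very negative length as well. That would require the two limits to be taken in the opposite order, which is not done here. Our proofs use that the environment is Gaussian, and they do not cover the lattice models in \cite{BGS}.
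\end{remark}

\section{The two groups of non-colliding Brownian motions}\label{sect2}
\subsection{Formula for the moments}\label{sect2.1}

Fix $t\in(0,1)$ and let $k=[tn]$. The Robinson--Schensted--Knuth correspondence associates with $B_1,\dots,B_k$ continuous functions $\xi_1\le\dots\le\xi_k$. They are defined by letting $\xi_{k-j+1}(x)+\dots+\xi_k(x)$ be the largest total weight of $j$ disjoint paths on the lines $1,\dots,k$ during $[0,x]$. Thus
\begin{equation}\label{2.1}
\xi_k(x)=L_k(x),\qquad \sum_{i=1}^k\xi_i(x)=\sum_{i=1}^kB_i(x),
\end{equation}
and the differences $\xi_i-\xi_j$ do not change if the same function is added to $B_1,\dots,B_k$.

We use two known facts. First, $(\xi_1,\dots,\xi_k)$ is Dyson's Brownian motion, i.e. $k$ Brownian motions started at $0$ and conditioned never to collide, \cite{OY}. Secondly, the correspondence preserves the last passage values of disjoint paths going from the first line to the last, \cite[Proposition 4.1]{DOV}. For two paths, and since the $\xi_i$ are ordered and vanish at $0$, this gives the following. Let $x_1\le x_2$. Among pairs $\gamma,\gamma'$ with $\gamma_k=x_1$, $\gamma'_k=x_2$ and $\gamma_i\le\gamma'_{i-1}$ for $1\le i\le k$, the largest total weight collected on the lines $1,\dots,k$ is
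\begin{equation}\label{2.2}
\xi_k(x_1)+\xi_k(x_2)-\min_{x_1\le y\le x_2}(\xi_k(y)-\xi_{k-1}(y)).
\end{equation}

Apply the same construction to the Brownian motions $B_{n+1-i}(1)-B_{n+1-i}(1-x)$, $1\le i\le n-k$. Call the result $\tilde\xi_1\le\dots\le\tilde\xi_{n-k}$, and set $\xi_{n+1-i}(x)=a-\tilde\xi_i(1-x)$. Then
\begin{equation}\label{2.3}
a-\max\{W(\gamma):\gamma_k=x\}=\xi_{k+1}(x)-\xi_k(x).
\end{equation}
Up to a null set, $C$ is therefore the event that the lower group $\xi_1,\dots,\xi_k$ and the independent upper group $\xi_{k+1},\dots,\xi_n$ do not collide.

Fix $x\in(0,1)$ and write $\lambda_j=\xi_j(x)/\sqrt n$. Let $\Delta$ be the Vandermonde determinant and set
\begin{equation*}
f_1(z)=z^{k-n}e^{nxz^2/2},\qquad f_2(z)=z^{-k}e^{n((1-x)z^2/2-\alpha z)}.
\end{equation*}
In this section $z,z_1,\dots,z_n$ are integration variables, and each $z_j$ runs over the line $\re z_j=-1$.

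\begin{lemma}\label{lem2.1}
On $\lambda_1<\dots<\lambda_n$ the measure $\PP(C,\lambda\in\cdot)$ has density
\begin{equation}\label{2.4}
c\int\Delta(z)\prod_{j=1}^nf_1(z_j)e^{-nz_j\lambda_j}\,d^nz\;\int\Delta(z)\prod_{j=1}^nf_2(z_j)e^{nz_j\lambda_j}\,d^nz,
\end{equation}
where $c$ does not depend on $\alpha$.
\end{lemma}

\begin{proof}
As in \cite{Jo13}, replace each of the two multiple starting points by an arithmetic progression with a small step. Dyson's Brownian motion on $[0,1]$ is then Brownian motion killed at the first collision, weighted by $\Delta(\text{final position})/\Delta(\text{initial position})$. Restricted to the event that the groups do not meet, $\xi$ is thus a system of $n$ Brownian paths killed at the first collision. At time $0$ the lower $k$ paths start from the progression, and the others start from points $r_1<\dots<r_{n-k}$ above it, integrated against $\Delta(r)\,dr$. At time $1$ the two groups have the opposite roles. By the Karlin--McGregor formula, \cite{KM}, the density at time $x$ is a product of two determinants.

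Let $\varphi_x$ be the centered Gaussian density with variance $x$. Let $\varphi_x^{(j)}$ be its $j$:th derivative if $j\ge0$, and its $|j|$-fold integral from $-\infty$ if $j<0$. Integrate out $r$ by Andr\'eief's identity and let the step tend to zero. The lower group gives the rows $\varphi_x^{(j)}$, $0\le j<k$. The upper group gives the rows
\begin{equation*}
\int_0^\infty r^j\varphi_x(y-r)\,dr=j!\,\varphi_x^{(-j-1)}(y),\qquad 0\le j<n-k.
\end{equation*}
In the same way the second determinant has the rows $\varphi_{1-x}^{(j)}(a-y)$, $-k\le j<n-k$. Since $\varphi_x^{(j)}(\sqrt n\lambda)$ is a constant times $\int z^je^{n(xz^2/2-z\lambda)}dz$ for every $j\in\mathbb Z$, we obtain (\ref{2.4}).
\end{proof}

By Parseval's formula, $\PP(C)$ is a constant independent of $\alpha$ times
\begin{equation*}
D_n=\int\Delta(z)^2\prod_{j=1}^nz_j^{-n}e^{n(z_j^2/2-\alpha z_j)}\,d^nz,
\end{equation*}
which is a multiple of the Toeplitz determinant $\det(\varphi_1^{(j-i-1)}(a))_{1\le i,j\le n}$, compare \cite{Wa}. Let $\langle\Pi\rangle$ be this integral with the extra factor $\Pi(z_1,\dots,z_n)$, divided by $D_n$.

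Set $Y_m=n^{-1}\sum_j\lambda_j^m$. Multiplication by $\lambda_j$ corresponds to the operator $n^{-1}\partial_{z_j}$ in the first integral in (\ref{2.4}), and to $-n^{-1}\partial_{z_j}$ in the second. Hence
\begin{equation}\label{2.5}
\EE_\alpha Y_m=\langle R_m\rangle=\langle\tilde R_m\rangle,\qquad \EE_\alpha Y_m^2=\langle R_m\tilde R_m\rangle,
\end{equation}
where
\begin{equation*}
R_m=\frac{n^{-1}\sum_j(n^{-1}\partial_{z_j})^m\big[\Delta(z)\prod_lf_1(z_l)\big]}{\Delta(z)\prod_lf_1(z_l)},
\end{equation*}
and $\tilde R_m$ is the same expression with $f_2$ and $-\partial_{z_j}$. By Taylor's formula and the residue theorem we have, as formal power series in $\sigma$,
\begin{equation}\label{2.6}
\sum_{m\ge0}\frac{\sigma^m}{m!}R_m=\frac1{2\pi i\sigma}\oint\frac{f_1(z+\sigma/n)}{f_1(z)}\prod_{l=1}^n\frac{z+\sigma/n-z_l}{z-z_l}\,dz,
\end{equation}
where the contour surrounds $z_1,\dots,z_n$ but not $0$. The product in (\ref{2.6}) multiplies the symbol of $D_n$ by a fractional linear factor. This is the counterpart of the ratio of Toeplitz determinants in \cite[Section 2.1]{Jo13}.

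\subsection{Proof of theorem \ref{thm1.2}}\label{sect2.2}

Write $P_j=n^{-1}\sum_lz_l^j$, $j\in\mathbb Z$, so that $P_0=1$. We need the next two lemmas, which will be proved in section \ref{sect4}.

\begin{lemma}\label{lem2.2}
There are numbers $\bar P_j$ such that $\langle\Pi(P)\rangle\to\Pi(\bar P)$ as $n\to\infty$ for every polynomial $\Pi$ in finitely many $P_j$. The series
\begin{equation}\label{2.7}
\sum_{j\ge0}\bar P_jz^{-j-1}\qquad\text{and}\qquad-\sum_{j\ge1}\bar P_{-j}z^{j-1}
\end{equation}
are the expansions of $\alpha+\eta(w)-z(w)$ in powers of $z=z(w)$ at $w=0$ and at $w=b^2$ respectively.
\end{lemma}

\begin{lemma}\label{lem2.3}
Fix $t\in(0,1)$. For $0<x<1$ there is a continuous, compactly supported probability density $\varrho(x,\cdot)$ on $\mathbb R$ with
\begin{equation}\label{2.8}
\int\lambda^m\varrho(x,\lambda)\,d\lambda=-\frac1{m+1}\big(\Res_{w=0}+\Res_{w=b^2}\big)S^{m+1}dz,\qquad m\ge0.
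\end{equation}
Let $c$ be a $t$-quantile of $\varrho(x,\cdot)$ and $\Sigma(x)=\int_{-\infty}^c\lambda\varrho(x,\lambda)\,d\lambda$. Then
\begin{equation}\label{2.9}
\Sigma'(x)=-\theta(1-\Psi(x,t)).
\end{equation}
If $x_-(t)<x<x_+(t)$, then $c=S(w(x,t))$ and $\varrho(x,c)>0$.
\end{lemma}

Let $G_n(z)=n^{-1}\sum_l(z-z_l)^{-1}$. The logarithm of the integrand in (\ref{2.6}) is
\begin{equation*}
\sigma\Big(xz-\frac{n-k}{nz}+G_n(z)\Big)+\sum_{r\ge2}\frac{\sigma^r}{n^{r-1}}E_r(z),
\end{equation*}
where $E_r$ is a linear combination, with bounded coefficients, of $1$, $z^{-r}$ and $G_n^{(r-1)}(z)$. Each coefficient of a power of $\sigma$ in the integrand is a rational function of $z$. Its integral is minus the sum of its residues at $0$ and $\infty$, and the expansions of $G_n$ at these points are (\ref{2.7}) with $P_j$ in place of $\bar P_j$. Consequently $R_m$ is a combination of a fixed finite set of monomials in the $P_j$, with coefficients that converge as $n\to\infty$. The same holds for $\tilde R_m$. Since
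\begin{equation*}
xz-\frac{1-t}z+(\alpha+\eta-z)=S,
\end{equation*}
lemma \ref{lem2.2} shows that $\langle R_m\rangle$ converges to the right side of (\ref{2.8}). It also shows that $\langle R_m\tilde R_m\rangle-\langle R_m\rangle\langle\tilde R_m\rangle\to0$.

By (\ref{2.5}), every $Y_m$ converges in $L^2(\PP_\alpha)$ to the corresponding moment of $\varrho(x,\cdot)$. The empirical measure of the $\lambda_j$ thus converges in probability to $\varrho(x,\cdot)$, and $\EE_\alpha Y_2$ is bounded. On $C$ the lower group consists of the $k$ smallest points, so (\ref{2.1}) gives
\begin{equation}\label{2.10}
n^{-3/2}\,\EE_\alpha\sum_{i=1}^kB_i(x)\to\Sigma(x),\qquad 0<x<1.
\end{equation}
If $x_-(t)<x<x_+(t)$ the $t$-quantile is unique, and $L_k(x)/\sqrt n=\lambda_k\to S(w(x,t))$ in probability.

The left side of (\ref{2.10}) vanishes at $x=0$, and by lemma \ref{lem4.1} (c) it is H\"older continuous in $x$, uniformly in $n$. By (\ref{2.9}) it therefore converges uniformly on $[0,1]$ to $-\theta\int_0^x(1-\Psi(y,t))\,dy$. By lemma \ref{lem4.1} (b) the variance of $\sum_{i\le k}B_i(x)$ under $\PP_\alpha$ is at most $n$. This gives (\ref{1.9}) and finishes the proof of theorem \ref{thm1.2}.

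\section{Asymptotics of the geodesic}\label{sect3}

Set $\Lambda=\theta n^{3/2}$ and define the \emph{slack} of a path by $s(\gamma)=\Lambda(a-W(\gamma))$. Then $C$ is the event that all slacks are non-negative. For the two groups obtained by cutting at level $k$, set
\begin{equation*}
g_k=\Lambda(\xi_{k+1}-\xi_k),\qquad d_k=\Lambda(\xi_k-\xi_{k-1}).
\end{equation*}
By (\ref{2.3}), $g_k(x)$ is the least slack of a path with $\gamma_k=x$, so $\Gamma_k$ minimizes $g_k$. For an interval $I$ we write $g_k(I)$ and $d_k(I)$ for the minima over $I$. Let $\mu_t$ be the measure $p(x,t)\,dx$.

For $\phi\in C^2[0,1]$ define the deterministic shift $h^{k,\phi}=(h_1,\dots,h_n)$ by
\begin{equation}\label{3.1}
h_i(x)=-\Lambda^{-1}\big(\phi(0)x+(\phi(x)-\phi(0))1_{i\le k}\big).
\end{equation}
Adding it to $B$ changes $s(\gamma)$ into $s(\gamma)+\phi(\gamma_k)$, and it does not change $d_{k'}$ for any $k'\le k$. In the rest of this section $0<t_1<t_2<1$ are fixed and $k_j=[t_jn]$.

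\begin{lemma}\label{lem3.1}
Let $\phi_1,\phi_2\in C^2[0,1]$, $h=h^{k_1,\phi_1}+h^{k_2,\phi_2}$ and $\kappa=\int\phi_1\,d\mu_{t_1}+\int\phi_2\,d\mu_{t_2}$. Uniformly over events $E\subset C$,
\begin{equation}\label{3.2}
\frac{\PP(B+h\in E)}{\PP(C)}=e^{\kappa}\,\PP_\alpha(E)+o(1).
\end{equation}
In particular,
\begin{equation}\label{3.3}
\frac{\PP\big(s(\gamma)\ge\phi_1(\gamma_{k_1})+\phi_2(\gamma_{k_2})\text{ for all }\gamma\big)}{\PP(C)}\to e^{-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
We use lemma \ref{lem4.1} and its notation. For the shift (\ref{3.1}) with $k=[tn]$,
\begin{equation*}
\ell_h=-\Lambda^{-1}\Big(\phi(0)\sum_{i=1}^nB_i(1)+\int_0^1\phi'(x)\,d\sum_{i=1}^kB_i(x)\Big).
\end{equation*}
Integration by parts, (\ref{1.9}) and lemma \ref{lem4.1} (d) give
\begin{equation*}
\EE_\alpha\ell_h\to\phi(0)+\int_0^1\phi'(x)(1-\Psi(x,t))\,dx=\int\phi\,d\mu_t.
\end{equation*}
For the shift in the statement we thus have $\EE_\alpha\ell_h\to\kappa$, while $\|h\|^2=O(n^{-2})$. By lemma \ref{lem4.1} (b), applied to $h$ and $2h$, we get $e^{\ell_h}\to e^\kappa$ in $L^2(\PP_\alpha)$. Now (\ref{3.2}) follows from lemma \ref{lem4.1} (a). Taking $E=C$ and changing the signs of the $\phi_j$ gives (\ref{3.3}).
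\end{proof}

\begin{lemma}\label{lem3.2}
Let $k=[tn]$. Let $I_1,\dots,I_N\subset[0,1]$ be closed intervals with disjoint interiors, and let $I_1',\dots,I'_{N'}\subset(0,1)$ be another such family. Under $\PP_\alpha$ the variables $g_k(I_i)$, $d_k(I'_j)$ converge jointly to independent exponential random variables with rates $\mu_t(I_i)$, $\mu_t(I_j')$. Rate zero means that the limit is $\infty$.
\end{lemma}

\begin{proof}
Since $\mu_t$ has no atoms, we can approximate step functions from both sides by smooth functions. It is therefore enough to prove that
\begin{equation}\label{3.4}
\PP_\alpha(g_k\ge\phi,\ d_k\ge\chi)\to\exp\Big(-\int(\phi+\chi)\,d\mu_t\Big)
\end{equation}
for smooth $\phi,\chi\ge0$, where $\chi$ has compact support in $(0,1)$. For $\chi=0$ this is (\ref{3.3}).

Take an interval in $(0,1)$ that contains the support of $\chi$ in its interior. Under $\PP$, given the other curves and the values of $\xi_k$ outside this interval, $\xi_k$ is a Brownian bridge conditioned to stay above $\xi_{k-1}$. Adding $\chi/\Lambda$ to $\xi_k$ maps the event $\{g_k\ge\phi+\chi,\ d_k\ge0\}$ onto $\{g_k\ge\phi,\ d_k\ge\chi\}$. By the Cameron--Martin formula it changes probabilities by the density
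\begin{equation*}
\exp\Big(\frac1\Lambda\int\chi''\xi_k\,dx-\frac1{2\Lambda^2}\int(\chi')^2dx\Big),
\end{equation*}
which is $1+O(n^{-1/4})$ when $\sup|\xi_k|\le n^{5/4}$. Now $\sup|\xi_k|$ is bounded by a supremum of centered Gaussian variables with variances at most $1$, and this supremum has mean $O(n)$. By Gaussian concentration and (\ref{1.3}),
\begin{equation*}
\PP(\sup|\xi_k|>n^{5/4}/2)\le e^{-cn^{5/2}}=o(\PP(C)).
\end{equation*}
The $\PP_\alpha$-probabilities of the two events thus differ by $o(1)$, and (\ref{3.4}) follows from the case $\chi=0$.
\end{proof}

Applied to $[0,x]$ and $[x,1]$, the lemma shows that
\begin{equation}\label{3.5}
\PP_\alpha\big(\Gamma_{[tn]}\le x,\ \Lambda(a-L)>r\big)\to\Psi(x,t)e^{-r},\qquad r\ge0.
\end{equation}

To compare different levels we introduce
\begin{equation*}
Q_k=\min\{s(\gamma)+s(\gamma'):\ \gamma_i\le\gamma'_{i-1}\text{ for }1\le i\le k\}.
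\end{equation*}
This is the least total slack of two paths that are disjoint up to level $k$. It is non-decreasing in $k$, because the number of constraints grows. By (\ref{2.2}) and (\ref{2.3}),
\begin{equation}\label{3.6}
Q_k=\min_{x\le y\le x'}\big(g_k(x)+d_k(y)+g_k(x')\big).
\end{equation}

\begin{lemma}\label{lem3.3}
For every $r>0$ we have $\PP_\alpha(Q_{k_1}\le r,\ Q_{k_2}\ge r+1)\to0$.
\end{lemma}

\begin{proof}
Let $k=[tn]$. Divide $[x_-(t),x_+(t)]$ into consecutive intervals $I_1,\dots,I_N$ of $\mu_t$-measure $1/N$, and set
\begin{equation*}
\bar Q_k=\min_{i<j<l}\big(g_k(I_i)+d_k(I_j)+g_k(I_l)\big)\ge Q_k.
\end{equation*}
By lemma \ref{lem3.2} the limit law of $\bar Q_k$ depends on $N$ but not on $t$.

Suppose that $C$ holds and that $Q_k<\min(\bar Q_k,M)$. Looking at a minimizer in (\ref{3.6}), we see that either $g_k<M$ somewhere outside $[x_-(t),x_+(t)]$, or $g_k(I_j)<M$ and $d_k(I_j)<M$ for some $j$. By lemma \ref{lem3.2} this has probability at most $M^2/N+o(1)$. Hence
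\begin{equation*}
0\le\EE_\alpha e^{-Q_k}-\EE_\alpha e^{-\bar Q_k}\le e^{-M}+M^2/N+o(1).
\end{equation*}
Letting $n$, $N$ and $M$ tend to infinity in this order, we find that $\EE_\alpha(e^{-Q_{k_1}}-e^{-Q_{k_2}})\to0$. The integrand is non-negative, so the lemma follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm1.3}]
Let $V_j=\Psi(\Gamma_{k_j},t_j)$. By (\ref{3.5}) each $V_j$ is asymptotically uniform on $(0,1)$. The main step is to show that
\begin{equation}\label{3.7}
\PP_\alpha(V_1<u_1,\ V_2>u_2)\to0\qquad\text{for }0<u_1<u_2<1.
\end{equation}
Set $\delta=(u_2-u_1)/2$, $x_1=X_{u_1}(t_1)$, $x_1'=X_{u_1+\delta}(t_1)$ and $x_2=X_{u_2}(t_2)$. Fix $M>0$ and an integer $N$. Divide $[x_-(t_2),x_+(t_2)]$ into intervals $I_1,\dots,I_N$ of $\mu_{t_2}$-measure $1/N$. Let $I_j'\subset(0,1)$ be a closed interval of measure at most $2/N$ with $I_j$ in its interior. Consider the following three events.
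\begin{itemize}
\item[(i)] There is a path $\gamma$ with $s(\gamma)\le M$, $\gamma_{k_1}\ge x_1'$ and $\gamma_{k_2}\le x_2$.
\item[(ii)] $d_{k_1}([x_1,x_1'])\le M$.
\item[(iii)] There is a $j$ such that $\Gamma_{k_2}\in I_j$ and $d_{k_2}(I_j')\ge3M+1$.
\end{itemize}
By lemma \ref{lem3.2}, (ii) fails with probability $e^{-M\delta}+o(1)$, and (iii) fails with probability at most $2(3M+1)/N+o(1)$. For (i), choose smooth functions with $0\le\phi_1\le1_{[x_1',1]}$, $0\le\phi_2\le1_{[0,x_2]}$ and
\begin{equation*}
\int\phi_1\,d\mu_{t_1}+\int\phi_2\,d\mu_{t_2}\ge1+\delta/2.
\end{equation*}
If $C$ holds and (i) fails, then $s(\gamma)\ge M(\phi_1(\gamma_{k_1})+\phi_2(\gamma_{k_2})-1)$ for all $\gamma$. By (\ref{3.3}) this has $\PP_\alpha$-probability at most $e^{-M\delta/2}+o(1)$.

Let $E_j$ be the event that $C$ holds, that $\Gamma_{k_1}<x_1$ and $\Gamma_{k_2}>x_2$, and that (i)--(iii) hold with this $j$. We claim that $\PP_\alpha(E_j)\to0$. On $E_j$ take $\gamma$ as in (i), and let $\gamma^\vee$ and $\gamma^\wedge$ be the coordinatewise maximum and minimum of $\gamma$ and $\Gamma$. The weight (\ref{1.1}) is a sum of functions of single coordinates, so
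\begin{equation*}
s(\gamma^\vee)+s(\gamma^\wedge)=s(\gamma)+s(\Gamma).
\end{equation*}
Since $s(\gamma^\wedge)\ge s(\Gamma)$, we get $s(\gamma^\vee)\le M$. The paths $\Gamma$ and $\gamma^\vee$ thus both have slack at most $M$. They lie on opposite sides of $[x_1,x_1']$ at level $k_1$, and they agree at level $k_2$, at a point of $I_j$.

Choose a smooth $\phi\ge0$ that vanishes on $I_j$ and equals $3M+1$ outside $I_j'$, and let $h=h^{k_2,\phi}$. In the environment $B+h$ all slacks are still non-negative. The slacks of $\Gamma$ and $\gamma^\vee$ are unchanged, and so are $d_{k_1}$ and $d_{k_2}$. By (ii) and (\ref{3.6}), $Q_{k_1}\le3M$ in this environment. On the other hand, we now have $g_{k_2}\ge3M+1$ outside $I_j'$, while $d_{k_2}\ge3M+1$ on $I_j'$. By (\ref{3.6}), $Q_{k_2}\ge3M+1$. Thus, on $E_j$,
\begin{equation*}
B+h\in C\cap\{Q_{k_1}\le3M,\ Q_{k_2}\ge3M+1\},
\end{equation*}
and the claim follows from (\ref{3.2}) and lemma \ref{lem3.3}.

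The upper limit of the probability in (\ref{3.7}) is therefore at most
\begin{equation*}
e^{-M\delta/2}+e^{-M\delta}+2(3M+1)/N.
\end{equation*}
Letting $N\to\infty$ and then $M\to\infty$ proves (\ref{3.7}). It follows that $(V_2-V_1)_+\to0$ in probability. Since also $\EE_\alpha(V_2-V_1)\to0$, we have $V_2-V_1\to0$. The function $\Psi(\cdot,t)$ is strictly increasing on $[x_-(t),x_+(t)]$, so we conclude that
\begin{equation}\label{3.8}
\Gamma_{[tn]}-X_{U_n}(t)\to0
\end{equation}
in probability for each $t\in(0,1)$.

It remains to consider the regularity of the curves. They are non-decreasing in $t$ by (\ref{3.5}), because $\Gamma_k$ is non-decreasing in $k$. By (\ref{1.9}) and lemma \ref{lem4.1} (c), the integral $\int_0^x(1-\Psi(y,t))\,dy$ is continuous in $t$ and tends to $0$ as $t\to0$. As $\Psi(\cdot,t)$ is continuous and monotone, it follows that $\Psi(x,t)$ is continuous in $t$, and that $\Psi(x,t)\to1$ as $t\to0$ for $x>0$. Reversing both coordinates in the model gives $\Psi(x,t)=1-\Psi(1-x,1-t)$. Hence $X_u(t)$ is continuous on $(0,1)\times[0,1]$. By monotonicity in $t$, (\ref{3.8}) at finitely many points now gives (\ref{1.11}). The joint convergence of $U_n$ and $\Lambda(a-L)$ is (\ref{3.5}) with $t=1/2$.
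\end{proof}

\begin{proof}[Proof of proposition \ref{prop1.4}]
Put $x=t+\epsilon y$, $w=1+\epsilon\omega$ and $\zeta=\omega^{-1}-\omega$. Then $z=1+\epsilon\zeta+O(\epsilon^2)$ and $\theta=b\epsilon^4$. The function $A-S$ is a primitive of $(z-1)\,dS$ and is real for $w>1$. Hence $\epsilon^{-2}\im S\to\im S_0$ and $\epsilon^{-3}\im(A-S)\to\im A_0$, with derivatives and locally uniformly in $\omega\in\mathbb C_+$, where
\begin{align*}
S_0&=t\omega^2-(1-t)\omega^{-2}+y\zeta,\\
A_0&=2t\Big(\omega-\frac{\omega^3}3\Big)+2(1-t)\Big(\frac1\omega-\frac1{3\omega^3}\Big)+\frac y2(\omega^2+\omega^{-2}).
\end{align*}
Here $dA_0=\zeta\,dS_0$. For $\omega=re^{i\beta}$ the equation $\im S_0=0$ reads
\begin{equation*}
y=\ell\cos\beta,\qquad \ell=\frac{2(tr^2+(1-t)r^{-2})}{r+r^{-1}}.
\end{equation*}
When it holds,
\begin{equation*}
\im A_0=\tfrac23\sin^3\beta\,\big(t(3r+r^3)-(1-t)(3r^{-1}+r^{-3})\big).
\end{equation*}
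This vanishes for $r^2=(1-q)/q$, and then $\ell=8(q(1-q))^{3/2}=8(r+r^{-1})^{-3}$.

For every $|y|<\ell$ we have thus found a solution of the limiting equations. The function $S_0$ has degree four and takes every real value on each real half axis, so $S_0'\ne0$ at this solution. Since also $\im\zeta\neq0$, the Jacobian of $(\im S_0,\im A_0)$ is non-zero. For small $\epsilon$ there is therefore a nearby solution of (\ref{1.7}), which is $w(x,t)$ by lemma \ref{lem1.1}. Consequently
\begin{equation*}
\epsilon\,p(t+\epsilon y,t)\to\frac{(r+r^{-1})^3\sin^3\beta}{3\pi}=\frac8{3\pi\ell}\Big(1-\frac{y^2}{\ell^2}\Big)^{3/2},\qquad |y|<\ell.
\end{equation*}
The right side has integral $1$. By Scheff\'e's lemma the distributions converge, and so do their quantiles.
\end{proof}

\section{Auxiliary results}\label{sect4}

This section contains the Gaussian estimates used above and the proofs of lemmas \ref{lem1.1}, \ref{lem2.2} and \ref{lem2.3}. For $h=(h_1,\dots,h_n)$ in the Cameron--Martin space, write $\|h\|^2=\sum_i\int(h_i')^2dx$ and $\ell_h=\sum_i\int h_i'\,dB_i$.

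\begin{lemma}\label{lem4.1}
\begin{itemize}
\item[(a)] If $E\subset C$, then $\PP(B+h\in E)=\PP(C)\,\EE_\alpha[1_Ee^{\ell_h-\|h\|^2/2}]$.
\item[(b)] $1\le\EE_\alpha e^{\ell_h-\EE_\alpha\ell_h}\le e^{\|h\|^2/2}$. In particular the variance of $\ell_h$ under $\PP_\alpha$ is at most $\|h\|^2$.
\item[(c)] $|\EE_\alpha\ell_h|\le Kn\|h\|$, where $K$ depends only on $\alpha$.
\item[(d)] $n^{-3/2}\,\EE_\alpha\sum_{i=1}^nB_i(1)\to-\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is the Cameron--Martin formula.

(b) The set $C$ is convex, since $L$ is a maximum of linear functionals. Gaussian measures are log-concave, \cite{Bo}, so by (a) the function
\begin{equation*}
r\mapsto\log\EE_\alpha e^{r\ell_h}-r^2\|h\|^2/2
\end{equation*}
is concave. It lies below its tangent at $0$, which gives the upper bound. The lower bound is Jensen's inequality.

(c) By Jensen's inequality, $r\,\EE_\alpha\ell_h\le r^2\|h\|^2/2-\log\PP(C)$. Take $r=\pm n/\|h\|$ and use (\ref{1.3}).

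(d) Let $F(a)=\PP(L\le a)$. The shift $h_i(x)=-rx$ lowers all weights by $r$, so
\begin{equation}\label{4.1}
\frac{F(a+r)}{F(a)}=e^{-nr^2/2}\,\EE_\alpha\exp\Big(-r\sum_{i=1}^nB_i(1)\Big).
\end{equation}
Thus $\log F$ is concave and $F'(a)/F(a)=-\EE_\alpha\sum_iB_i(1)$. By concavity we may differentiate the limit (\ref{1.3}) in $\alpha$, and $I'(\alpha)=-\theta$.
\end{proof}

\begin{proof}[Proof of lemma \ref{lem2.2}]
From the definition of $D_n$ we have
\begin{equation*}
\langle e^{-\sigma P_1}\rangle=F(a+\sigma n^{-3/2})/F(a).
\end{equation*}
By (\ref{4.1}) and lemma \ref{lem4.1} (b), (d), these entire functions of $\sigma$ are locally bounded and converge to $e^{\sigma\theta}$. Hence
\begin{equation}\label{4.2}
\langle P_1^r\rangle\to(-\theta)^r,\qquad r\ge0.
\end{equation}
Integration by parts against the vector field $\sum_lz_l^m\partial_{z_l}$, $m\in\mathbb Z$, gives the loop equations
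\begin{equation}\label{4.3}
\big\langle(T_m+P_{m+1}-\alpha P_m-P_{m-1})\Pi\big\rangle=-\frac1{n^2}\sum_jj\Big\langle P_{m+j-1}\frac{\partial\Pi}{\partial P_j}\Big\rangle,
\end{equation}
where $T_m=\sum_{r=0}^{m-1}P_rP_{m-1-r}$ for $m\ge0$, and $T_m=-\sum_{r=1}^{-m}P_{-r}P_{m-1+r}$ for $m<0$.

Let the degree of a monomial $\prod P_{j_i}$ be $\sum|j_i|$, and consider all monomials of degree at most some fixed number. In each one that is not a power of $P_1$, choose a factor $P_j$ with $j\ge2$ or $j\le-1$. Solve (\ref{4.3}) for this monomial, with $m=j-1$ in the first case and $m=j+1$ in the second. No monomial of higher degree appears. We obtain a square linear system for the averages of these monomials, with the numbers $\langle P_1^r\rangle$ as data.

At $n=\infty$ the system is unitriangular. Indeed, give $P_j$ the rank $j^2$ if $j\ge0$ and $2j^2$ if $j<0$, and add ranks in a product. Then each monomial is expressed through monomials of smaller rank. The system is therefore invertible for large $n$, and by (\ref{4.2}) its solution converges to that of the limiting system. Define $\bar P_j$ recursively by $\bar P_0=1$, $\bar P_1=-\theta$ and
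\begin{equation}\label{4.4}
\bar T_m+\bar P_{m+1}-\alpha\bar P_m-\bar P_{m-1}=0,\qquad m\in\mathbb Z.
\end{equation}
Evaluation at $\bar P$ solves the limiting system, so $\langle\Pi(P)\rangle\to\Pi(\bar P)$.

By (\ref{4.4}), $\bar P_{-1}=-\alpha-\theta$, and both series in (\ref{2.7}) satisfy
\begin{equation}\label{4.5}
G^2+\Big(z-\alpha-\frac1z\Big)G=1-\frac{\alpha+\theta}z.
\end{equation}
For $G=\alpha+\eta-z$ this equation becomes $z\eta^2-(z^2-\alpha z+1)\eta+\theta=0$, which is an identity for the functions (\ref{1.4}) when (\ref{1.2}) holds. Equation (\ref{4.5}) has only one solution that is bounded at $z=\infty$, and only one that is bounded at $z=0$. The function $\alpha+\eta-z$ is bounded at $w=0$, where $z=\infty$, and at $w=b^2$, where $z=0$. This identifies the two series.
\end{proof}

\begin{proof}[Proof of lemmas \ref{lem1.1} and \ref{lem2.3}]
Fix $t$. In partial fractions,
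\begin{equation}\label{4.6}
S(w)=\text{const}+btw+\frac{bx}w+\frac{(1-t)b^3(1-b^2)}{w-b^2}-\frac{(1-x)(1-b^2)}{b(w-1)}.
\end{equation}

\emph{The roots of $S=\lambda$.} The function $S$ has degree four. It goes from $+\infty$ to $-\infty$ on $(0,b^2)$ and from $-\infty$ to $+\infty$ on $(1,\infty)$. For real $\lambda$ there is thus at most one root in $\mathbb C_+$. For $\lambda\in\mathbb C_+$ there is no real root, so the number of roots in $\mathbb C_+$ is constant. Taking $\lambda$ large in (\ref{4.6}), we see that there are two such roots $w_1,w_2$, and that they are then close to $\infty$ and $1$.

The unordered pair $\{w_1,w_2\}$ extends continuously in $(x,\lambda)$ to real $\lambda$. A simple real root belongs to the pair exactly when $S'>0$ there. For all but finitely many real $\lambda$ there is such a root in $(1,\infty)$. By continuity one member of the pair lies in $(1,\infty)$ for every real $\lambda$. Call the other member $\hat w=\hat w(x,\lambda)$. It is the root in $\mathbb C_+$ if there is one, and otherwise it is a real root with $S'\ge0$. Write
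\begin{equation*}
z(\hat w)=v-i\pi\varrho.
\end{equation*}
Then $\varrho\ge0$ is continuous, and $\varrho>0$ exactly when $\hat w\in\mathbb C_+$. The function $v$ is locally bounded, and it is continuous where $\varrho>0$. For large $|\lambda|$ all roots are real, so $\varrho$ has compact support in $\lambda$, locally uniformly in $x$.

\emph{The moments.} The function
\begin{equation*}
z(w_1)+z(w_2)+\frac{\lambda-\alpha}{1-x}
\end{equation*}
is analytic for $\lambda\in\mathbb C_+$ and is $O(1/\lambda)$ at infinity, by (\ref{1.5}). Its imaginary part on the real line is $-\pi\varrho$, so it is the Cauchy transform of $\varrho$. Change variables from $\lambda$ to $w$ in the contour integral for its Laurent coefficients and integrate by parts. This gives
\begin{equation*}
\int\lambda^m\varrho\,d\lambda=\frac1{m+1}\big(\Res_{w=1}+\Res_{w=\infty}\big)S^{m+1}dz.
\end{equation*}
The four residues sum to zero, so (\ref{2.8}) follows. For $m=0$ the two residues above are $1-t$ and $t$, so $\varrho$ is a probability density.

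\emph{Conservation laws.} Set
\begin{equation*}
H(x,\lambda)=\int_{-\infty}^\lambda\varrho\,d\lambda',\qquad J(x,\lambda)=\int_{-\infty}^\lambda\varrho v\,d\lambda'.
\end{equation*}
Since $\partial_xS=z$, a simple root satisfies $\partial_xw_i=-z(w_i)\partial_\lambda w_i$. Hence the functions $Z_j=(z(w_1)^j+z(w_2)^j)/j$ satisfy $\partial_xZ_j+\partial_\lambda Z_{j+1}=0$ for $\lambda\in\mathbb C_+$. They are continuous up to the real line, so the imaginary parts of their boundary values satisfy the same equations as distributions. For $j=1,2$ we get, after integration in $\lambda$,
\begin{equation}\label{4.7}
\partial_xH=-\varrho v,\qquad\partial_xJ=-\varrho v^2+\frac{\pi^2}3\varrho^3.
\end{equation}
The right sides are continuous, so $H$ and $J$ are $C^1$.

\emph{Explicit values.} A primitive of $Z_j$ in $\lambda$ is obtained by evaluating a primitive of $z^jdS/j$ at $w_1$ and $w_2$ and adding. The root in $(1,\infty)$ contributes a constant to the imaginary part, and $\hat w<0$ when $\lambda$ is large and negative. Therefore
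\begin{equation}\label{4.8}
H=-\frac1\pi\im\int_{-1}^{\hat w}z\,dS=t-\frac1\pi\im A(\hat w),\qquad
J=-\frac1{2\pi}\im\int_{-1}^{\hat w}z^2\,dS,
\end{equation}
where the integration is through $\mathbb C_+$. Up to the differential of a real rational function,
\begin{equation*}
z^2\,dS=\frac{(w-b^2)^2(w+1)}{b\,w^4(w-1)}\,dw,
\end{equation*}
which has residue $2\theta$ at $1$ and $-2\theta$ at $0$. For real $\hat w$ we thus have
\begin{equation}\label{4.9}
\begin{array}{c|cccc}
\hat w\in&(-\infty,0)&(0,b^2)&(b^2,1)&(1,\infty)\\\hline
H&0&t&1&t\\
J&0&-\theta&-\theta&0
\end{array}
\end{equation}

The set $\mathcal I_x=\{c:H(x,c)=t\}$ is a compact interval. If it is not a point, then $\varrho=0$ on it. So $\varrho$ and $J$ are constant on $\mathcal I_x$, and we call their values $\varrho_*(x)$ and $J_*(x)$. If $x'\to x$, every point of $\mathcal I_{x'}$ approaches $\mathcal I_x$, and hence $\varrho_*$ is continuous. By (\ref{4.8}), $w$ solves (\ref{1.7}) if and only if $w=\hat w(x,c)$ for some $c\in\mathcal I_x$ with $\varrho(x,c)>0$. Thus (\ref{1.7}) is solvable exactly when $\varrho_*(x)>0$. The solution is then unique, $c=S(w)$, and
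\begin{equation}\label{4.10}
\theta p(x,t)=\frac{\pi^2}3\varrho_*(x)^3.
\end{equation}

\emph{The derivatives of $\Sigma$.} We have
\begin{equation*}
\Sigma(x)=\max_c\Big(tc-\int_{-\infty}^cH(x,\lambda)\,d\lambda\Big),
\end{equation*}
and the set of maximizers is $\mathcal I_x$. By (\ref{4.7}) the $x$-derivative of the bracket is $J(x,c)$, which has the same value at all maximizers. Hence $\Sigma'=J_*$.

To differentiate $J_*$, let $x'\to x$, take $c'\in\mathcal I_{x'}$ and let $c$ be the nearest point of $\mathcal I_x$. Write $v=v(x,c)$ and $\varrho_*=\varrho_*(x)$. Going from $(x,c)$ to $(x',c)$ changes $H$ by $(-\varrho_*v+o(1))(x'-x)$, and it changes $J$ by $(\pi^2\varrho_*^3/3-\varrho_*v^2+o(1))(x'-x)$. Going on to $(x',c')$ brings $H$ monotonically back to $t$, and along this segment $dJ=v(x',\lambda)\,dH$. So $J$ changes by a further $(\varrho_*v^2+o(1))(x'-x)$. This is true also when $\varrho_*=0$, because $v$ is locally bounded. We conclude that
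\begin{equation}\label{4.11}
\Sigma''=J_*'=\frac{\pi^2}3\varrho_*^3.
\end{equation}

\emph{The endpoints.} On the real line $\partial_xS'=z'<0$. Let $x_-$ be the supremum of those $x\in(0,1)$ for which $S'>0$ somewhere on $(0,b^2)$, and let $x_+$ be the infimum of those for which $S'<0$ somewhere on $(1,\infty)$. By (\ref{4.6}), $S'(0)=t/b>0$ when $x=0$, and $S'(1)=-(1-t)b/(1-b^2)<0$ when $x=1$. So both sets are non-empty, $x_->0$ and $x_+<1$.

If $x<x_-$, then $\hat w\in(0,b^2)$ for some $\lambda$, and (\ref{4.9}) gives $\varrho_*=0$ and $J_*=-\theta$. If $x>x_+$, then for some $\lambda$ there are two roots in $(1,\infty)$ with $S'>0$, and (\ref{4.9}) gives $\varrho_*=0$ and $J_*=0$. Since $J_*$ is continuous, $x_-<x_+$. Finally, if $x_-<x<x_+$, then $S'<0$ on $(0,b^2)$ and $S'>0$ on $(1,\infty)$, so $\hat w$ never lies in these two intervals. By (\ref{4.9}), $\hat w$ is then not real when $H=t$, i.e. $\varrho_*>0$.

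Together with (\ref{4.10}) and (\ref{4.11}) this shows that $p(\cdot,t)$ is continuous, that it is positive exactly on $(x_-,x_+)$, and that $\Sigma'=-\theta+\theta\Psi$. Taking $x>x_+$ gives $\Psi(1,t)=1$. Both lemmas are proved.
\end{proof}

\end{document}
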